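\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rank}{\operatorname{rank}}
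\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\title[Generic rank of Nash functions of periods]{Generic rank of Nash functions of periods and the Betti map in arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Gao computes the generic rank of the Betti map on a subvariety of an abelian scheme. We compute the generic rank of every Nash (real-analytic and semi-algebraic) map of the Betti coordinates, and more generally of every Nash map of the periods of an admissible variation of mixed Hodge structure. The fibers of such a map are only real-analytic, but we show that its rank is still governed by the complex quotients of the period map. As an application we extend the Betti rank formula, and the Zariski closedness of the degeneracy loci, to variations of arbitrary weights. Another application is a dimension formula for the image of archimedean local heights, which for tori is the formula of Draisma--Rau--Yuen for the dimension of an amoeba. The tools are the mixed Ax--Schanuel theorem and a splitting result for products of period maps.
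\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an abelian scheme $\cA \to S$ of relative dimension $g$ over a smooth irreducible complex variety, and an irreducible closed subvariety $X \subseteq \cA$ which dominates $S$. On a small connected open subset $O$ of $X^{\sm}(\C)$, write a logarithm of each point in a basis of the period lattice. The coefficients form the \textbf{Betti map}
\[
b \colon O \to \R^{2g}.
\]
We assume that $\Z X$ is Zariski dense in $\cA$; otherwise one replaces $\cA$ by the smallest torsion coset containing $X$. After a finite \'etale covering of $S$, we also assume that every abelian subvariety of the geometric generic fiber comes from an abelian subscheme $\cB$ of $\cA$. For such a $\cB$, let $H_{\cB} \subseteq \R^{2g}$ be its real first homology. Let $d_{\cB}$ be the dimension of the image of $X$ under $\cA \to \cA/\cB$ followed by the modular map to the universal abelian variety.

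The generic rank of $b$ was studied by Andr\'e--Corvaja--Zannier \cite{ACZ} and determined by Gao \cite[Theorem~1.1]{Gao}, whose criterion amounts to
\begin{equation}\label{EqGao}
\rank b = \min_{\cB} \big( 2d_{\cB} + \dim H_{\cB} \big).
\end{equation}
Gao--Zhang \cite{GZ} extended this to normal functions of weight $-1$. Han--Luo--Yu \cite{HLY} and Nguyen-Dang \cite{ND} extended it to semiabelian families. Each of these results concerns one particular map, attached to Hodge structures of weights $\ge -2$.

The \textbf{\textit{goal}} of this paper is to remove both restrictions. The result is stronger than \eqref{EqGao} already for abelian schemes. A \textit{Nash map} is a real-analytic map which is locally semi-algebraic, for example a polynomial map.

\begin{thm}\label{ThmAbelian}
Let $\psi$ be a Nash map from a neighborhood of $b(O)$ to $\R^m$. Then
\[
\rank (\psi \circ b) = \min_{\cB} \Big( 2d_{\cB} + \max_{x \in O} \dim \dd\psi_{b(x)}(H_{\cB}) \Big).
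\]
\end{thm}

Formula \eqref{EqGao} is the case $\psi = \mathrm{id}$. It tells how many Betti coordinates are independent on $X$, whereas Theorem~\ref{ThmAbelian} tells which coordinates, and which polynomials in them, are independent.

\begin{cor}\label{CorSimple}
Assume that the geometric generic fiber of $\cA$ is simple, and that the image of $X$ in the universal abelian variety has dimension $d \ge 1$.
\begin{enumerate}
\item[(i)] Any $m$ algebraically independent polynomials in the Betti coordinates define a map of generic rank $\min(m,2d)$ on $O$.
\item[(ii)] The map $(x_1,\ldots,x_m) \mapsto b(x_1)+\cdots+b(x_m)$ on $O^m$ has generic rank $\min(2md,2g)$.
\end{enumerate}
\end{cor}

\subsection{Variations of mixed Hodge structure}
Now let $\V$ be any admissible graded-polarizable variation of mixed $\Z$-Hodge structure on a smooth irreducible quasi-projective variety $S$. Let $G$ be its connected algebraic monodromy group and $P$ its generic Mumford--Tate group. On the universal covering, the Hodge filtration gives a period map $\varphi \colon \tilde S \to \check D$, where $\check D$ is an orbit of $G(\C)$ in a flag variety.

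Let $\cN$ be the set of connected $\Q$-subgroups of $G$ which are normal in $P$. For $N \in \cN$ and $z \in \check D$, write $\fn z$ for the tangent space at $z$ of the orbit $N(\C)z$. Let $d_N$ be the generic complex rank of the quotient period map $\tilde S \to N(\C)\backslash \check D$. Here is our main result.

\begin{thm}\label{ThmMain}
Let $O \subseteq \tilde S$ be open and connected, and let $\beta$ be a Nash map from a neighborhood of $\varphi(O)$ in $\check D$ to $\R^m$. Set $r_N = \max_{s \in O} \dim_{\R} \dd\beta(\fn \varphi(s))$. Then
\[
\rank (\beta \circ \varphi|_O) = \min_{N \in \cN} (2d_N + r_N).
\]
If $S = \prod_i S_i$ and $\V$ is the external direct sum of variations on the $S_i$, then the minimum is attained at a product subgroup $N = \prod_i N_i$.
\end{thm}

The map $\beta$ need not be equivariant under any group. Its fibers need not be complex, and its rank may be odd. For example, on the Teichm\"uller space of genus $g \ge 2$, the imaginary part of the period matrix has generic rank $\min(6g-6,\, g(g+1)/2)$, since $\cN = \{1,\mathrm{Sp}_{2g}\}$.

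\subsection{Two applications}
Deligne attached to each mixed Hodge structure a real operator $\delta$ and a real splitting of the weight filtration $W$; see \S\ref{SectionBetti}. We call this splitting, as a function on $\tilde S$, the \textbf{Betti map} $b_{\V}$ of $\V$. For a section of an abelian scheme it is the usual Betti map. For a subvariety of $\mathbb{G}_{\mathrm m}^t$ it is the argument map.

\begin{thm}\label{ThmAllWeights}
For $\V$ of arbitrary weights,
\[
\rank b_{\V} = \min_{N \in \cN} \big( 2d_N + \dim W_{-1}\fn \big).
\]
\end{thm}

This covers higher normal functions (see Proposition~\ref{PropNormalFunction}) and iterated extensions of any length, such as polylogarithms.

For the second application, assume that $\V$ has weights in $\{0,-1,-2\}$, with $\mathrm{Gr}^W_0 \V = \Z(0)^a$ and $\mathrm{Gr}^W_{-2}\V = \Z(1)^t$. Then $\delta$ is a single-valued map $S(\C) \to \R^{at}$. Up to normalization it is the matrix of archimedean biextension heights \cite{Hain}. For a section of a semiabelian scheme, it is the image of the section modulo the maximal compact subgroup of each fiber.

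\begin{thm}\label{ThmHeights}
In this situation,
\[
\rank \delta = \min_{N \in \cN} \big( 2d_N + \dim W_{-2}\fn \big).
\]
\end{thm}

For $X \subseteq \mathbb{G}_{\mathrm m}^t$, this says that the amoeba of $X$ has dimension $\min_T (2\dim X/T + \dim T)$, where $T$ runs over the subtori. That case is the theorem of Draisma--Rau--Yuen \cite{DRY}.

\subsection{The degeneracy locus}
For an irreducible closed subvariety $Y \subseteq S$, define its \textit{Betti corank} by $\kappa(Y) = 2\dim Y - \rank b_{\V|Y^{\sm}}$.

\begin{thm}\label{ThmClosed}
Let $\V$ have arbitrary weights and let $t \in \Z$. The union of all $Y$ with $\kappa(Y) \ge t$ is Zariski closed in $S$, and each of its irreducible components has Betti corank $\ge t$.
\end{thm}

For the corresponding statements about abelian schemes, normal functions of weight $-1$, and the mixed Betti map of a semiabelian scheme, see \cite[Theorem~1.8]{Gao}, \cite{GZ} and \cite{ND}.

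\subsection{Method and scope}
The use of Ax--Schanuel on a generic fiber is Gao's \cite[\S 6]{Gao}. It needs complex fibers, so we first separate holomorphic and antiholomorphic variables, as in \cite{ACZ}, and work on the product of $S$ with its complex conjugate. Ax--Schanuel then produces a normal subgroup of $G \times G$. This subgroup need not be a product, and by itself it may give no information (Remark~\ref{RmkAmoeba}).

The main new step is Proposition~\ref{PropProduct}, which replaces this subgroup by the product of its projections. The tangent space argument there is modelled on the classical computation of the dimension of a sum of subvarieties of an abelian variety; see \cite[Chapter~8]{Debarre}. The constructibility argument for Theorem~\ref{ThmClosed} follows an idea of Baldi--Urbanik \cite{BU}.

All our results are over $\C$. We do not prove the analogue of \eqref{EqGao} for N\'eron--Tate line bundles in positive characteristic, nor its arithmetic counterpart, the relative Bogomolov conjecture.

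\subsection{Outline of the paper}
In \S\ref{SectionNotation} we fix notation. In \S\ref{SectionBetti} we define the Betti map and compute its rank along orbits. In \S\ref{SectionAS} we put Ax--Schanuel in the form that we need. The core is \S\ref{SectionProduct}--\ref{SectionReal}, where Theorem~\ref{ThmMain} is proved. The other rank formulas are deduced in \S\ref{SectionSummary}, and Theorem~\ref{ThmClosed} is proved in \S\ref{SectionClosed}.

\section{Convention and Notation}\label{SectionNotation}

For a real-analytic map on a connected manifold, $\rank$ denotes the maximal real rank of its differential. It is attained outside a proper analytic subset. For a holomorphic map, $\rank_{\C}$ denotes the maximal complex rank.

\subsection{Period maps}
A \textit{variation} is an admissible graded-polarizable variation of mixed $\Z$-Hodge structure on a smooth irreducible quasi-projective variety. Let $\V$ be a variation on $S$, and trivialize $\V_{\Q}$ over $\tilde S$, with fiber $(V,W)$. The Hodge filtration gives a holomorphic map $\varphi \colon \tilde S \to \Fl$ to a flag variety of $V_{\C}$, equivariant for monodromy. The group $G \subseteq \GL(V)$ is the identity component of the Zariski closure of the monodromy group.

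We use the following facts. For (H1) and (H2) see \cite[\S\S 4--5]{Andre}. Fact (H3) comes from the theorem of the fixed part; see \cite{GK, Chiu}.
\begin{enumerate}
\item[(H1)] There is a $\Q$-group $P \subseteq \GL(V)$ which contains the Mumford--Tate group at each point of $\tilde S$, and equals it outside a countable union of proper closed analytic subsets. Its unipotent radical is $W_{-1}P$.
\item[(H2)] The group $G$ is a normal subgroup of $P$, and $G/W_{-1}G$ is semisimple. In particular the radical of $G$ is unipotent.
\item[(H3)] The image $\varphi(\tilde S)$ lies in a single orbit $\check D$ of $G(\C)$.
\end{enumerate}

Gothic letters denote Lie algebras. If $A$ is a normal algebraic subgroup of $G_{\C}$, then its orbits in $\check D$ are the fibers of a $G(\C)$-equivariant submersion $\check D \to A\backslash \check D$ of algebraic varieties. In particular they are closed.

The set $\cN$ is countable. For $N \in \cN$, the space $\fn$ is a mixed Hodge substructure of $W_0\gl(V)$ at every point of $\tilde S$, by (H1). The number $d_N$ is the maximal rank of
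\begin{equation}\label{EqdN}
T_s\tilde S \to T_{z}\check D/\fn z, \qquad z = \varphi(s).
\end{equation}

\begin{defn}
A point $s \in \tilde S$ is \textbf{general} if its Mumford--Tate group is $P$ and \eqref{EqdN} has rank $d_N$ for every $N \in \cN$.
\end{defn}

The points which are not general form a countable union of proper closed analytic subsets.

\subsection{Algebraic maps}\label{SubsectionAlgMaps}
A holomorphic map $\beta$ from an open subset of $\check D$ to $\C^m$ is \textit{algebraic} if its components are locally algebraic over $\C(\check D)$. If $Z \subseteq \check D$ is a closed subvariety, then each irreducible analytic component of $Z \cap \beta^{-1}(c)$ has the same dimension as its Zariski closure. Indeed, locally the graph of $\beta$ is an open subset of the normalization of its Zariski closure, and there $Z \cap \beta^{-1}(c)$ is given by algebraic equations.

\subsection{Linear algebra}
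Let $B$ be a linear map on a finite dimensional vector space, and let $T$ be a subspace. For any subspace $E$, set
\[
c(E) = \dim \big((T+E)/E\big) + \dim B(E).
\]

\begin{lemma}\label{LemmaLinear}
\begin{enumerate}
\item[(i)] We have $\dim B(T) \le c(E)$ for every $E$.
\item[(ii)] If equality holds in (i) for $E$ and for $E'$, then it holds for $E+E'$.
\item[(iii)] If $E \subseteq E' \subseteq E+T$, then $c(E') \le c(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $B(T) \subseteq B(T+E)$.

For (ii), note that $\dim (T+E)/E = \dim T - \dim (T\cap E)$. The inclusions
\[
(T\cap E)+(T\cap E') \subseteq T \cap (E+E'), \qquad B(E\cap E') \subseteq B(E)\cap B(E')
\]
give $c(E+E')+c(E\cap E') \le c(E)+c(E')$. Now apply (i) to both terms on the left.

For (iii), passing from $E$ to $E'$ lowers the first term of $c$ by $\dim E'/E$, and raises the second by at most that much.
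\end{proof}

\section{Betti map in arbitrary weight}\label{SectionBetti}

\subsection{Definition}
Let $(W,F)$ be a mixed Hodge structure on $V_{\R}$. We recall the following from \cite[\S 2]{CKS}. There is a unique bigrading $V_{\C} = \bigoplus I^{p,q}$ which splits $W$ and $F$ and satisfies
\begin{equation}\label{EqDeligne}
\overline{I^{p,q}} \subseteq I^{q,p} \oplus \bigoplus_{p'<q,\ q'<p} I^{p',q'}.
\end{equation}
The space $\Lambda = \bigoplus_{p,q<0} I^{p,q}(\gl(V))$ is a nilpotent Lie algebra stable under conjugation. It does not change when $F$ is replaced by $e^{\lambda}F$ with $\lambda \in \Lambda$. There is a unique real $\delta = \delta(F) \in \Lambda$ such that $(W,e^{-i\delta}F)$ is split over $\R$.

Let $b(F) \in \gl(V_{\R})$ be the operator which acts by $p+q$ on the space $I^{p,q}$ of this split structure. It is a real splitting of $W$. Both $b$ and $\delta$ are compatible with morphisms, duals and tensor products. In particular they are equivariant under the real automorphisms of $(V,W)$.

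The filtrations which define a mixed Hodge structure form an open subset of $\check D$. On it, $b$ and $\delta$ are real-analytic and semi-algebraic, hence Nash. We set $b_{\V} = b \circ \varphi$.

\subsection{Rank along orbits}

\begin{lemma}\label{LemmaOrbit}
Let $N \in \cN$ and $F \in \varphi(\tilde S)$. Then $\dd b(\fn F) = W_{-1}\fn_{\R}$. In the situation of Theorem~\ref{ThmHeights}, we also have $\dd\delta(\fn F) = W_{-2}\fn_{\R}$.
\end{lemma}

\begin{proof}
Set $\fl = \Lambda \cap \fn_{\C}$. We first check that
\begin{equation}\label{EqDecomp}
\fn_{\C} = \fn_{\R} + \fl + F^0\fn_{\C}.
\end{equation}
Let $\xi \in I^{p,q}(\fn)$. Only the case $p<0\le q$ needs an argument. There $\overline{\xi} \in F^0\fn_{\C} + \fl$ by \eqref{EqDeligne}, and $\xi = (\xi+\overline\xi) - \overline\xi$. Since $F^0\fn_{\C}$ fixes $F$, it remains to differentiate along $\fn_{\R}$ and along $\fl$.

By equivariance, the derivative of $b$ along $\xi \in \fn_{\R}$ is $[\xi,b(F)]$. By functoriality, $\ad b(F)$ preserves $\fn_{\R}$ and splits its weight filtration. The weights are $\le 0$, so $[\fn_{\R},b(F)] = W_{-1}\fn_{\R}$.

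Let $\lambda \in \fl$. By functoriality $\ad\delta$ preserves $\fl$, so $\fl + \C\delta$ is a subalgebra of $\Lambda$ defined over $\R$, with $\fl$ as an ideal. In a unipotent group over $\R$, each complex point $h$ is uniquely of the form $e^{\mu}e^{i\delta'}$ with $\mu,\delta'$ real: one solves $\overline h^{-1}h = e^{2i\delta'}$. So we can write
\[
e^{\lambda}e^{i\delta} = e^{\mu}e^{i\delta'}, \qquad \mu,\delta' \in \fl_{\R}+\R\delta.
\]
Uniqueness modulo $\fl$ gives $\mu \in \fl_{\R}$. Now $e^{\lambda}F = e^{\mu}e^{i\delta'}(e^{-i\delta}F)$, and hence
\[
b(e^{\lambda}F) = \Ad(e^{\mu})\,b(F) \in b(F) + W_{-1}\fn_{\R}.
\]
This proves the first assertion.

In the situation of Theorem~\ref{ThmHeights}, we have $\Lambda = W_{-2}\gl(V_{\C}) = \mathrm{Hom}(\mathrm{Gr}^W_0,\mathrm{Gr}^W_{-2})_{\C}$. This algebra is abelian, and $G$ acts trivially on it. So $\delta$ is invariant under $N(\R)$, and $\delta(e^{\lambda}F) = \delta(F) + \mathrm{Im}\,\lambda$ for $\lambda \in \fl = W_{-2}\fn_{\C}$. We conclude by \eqref{EqDecomp}.
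\end{proof}

\section{Weak Ax--Schanuel at a general point}\label{SectionAS}

We use the following case of the mixed Ax--Schanuel theorem of Gao--Klingler \cite{GK} and Chiu \cite{Chiu}. An \textit{analytic subset} of $\tilde S$ here means a closed analytic subset of an open subset.

\begin{thm}\label{ThmAS}
Let $L$ be an irreducible analytic subset of $\tilde S$ whose image in $S$ is Zariski dense. Then
\[
\dim S + \dim \varphi(L)^{\Zar} \ge \dim L + \dim \check D.
\]
\end{thm}

Now let $L$ be an irreducible analytic subset of $\tilde S$ which contains a general point, and let $Y \subseteq S$ be the Zariski closure of its image. Outside countably many proper analytic subsets of $L$, every $s \in L$ is general, is a smooth point of $L$, and lies over $Y^{\sm}$. Fix such an $s$ and put $z = \varphi(s)$. The choice of $s$ gives a lift $\tilde Y \to \tilde S$ of the universal covering of $Y^{\sm}$. Let $N \subseteq G$ be the resulting connected algebraic monodromy group of $Y^{\sm}$.

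\begin{lemma}\label{LemmaAS}
We have $N \in \cN$. The orbit $N(\C)z$ contains $\varphi(\tilde Y)$ and $\varphi(L)$, and
\[
d_N + \dim N(\C)z - \dim \varphi(L)^{\Zar} \le \dim S - \dim L.
\]
\end{lemma}

\begin{proof}
The Mumford--Tate group at $s$ is $P$. So $P$ is also the generic Mumford--Tate group of $\V|Y^{\sm}$. Applying (H2) and (H3) to $Y^{\sm}$ gives $N \in \cN$ and $\varphi(\tilde Y) \subseteq N(\C)z$. This orbit is closed in $\check D$ and $L$ is irreducible, so the orbit contains $\varphi(L)$.

The germ of $L$ at $s$ lies in $\tilde Y$. As $L$ is irreducible, this germ is Zariski dense in $Y$, and its image is Zariski dense in $\varphi(L)^{\Zar}$. Theorem~\ref{ThmAS} for $Y^{\sm}$ gives
\[
\dim N(\C)z - \dim \varphi(L)^{\Zar} \le \dim Y - \dim L.
\]
Finally $T_s\tilde Y$ lies in the kernel of \eqref{EqdN}, and $s$ is general. So $\dim Y \le \dim S - d_N$.
\end{proof}

\section{Holomorphic maps on a product}\label{SectionProduct}

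In this section $S = S_1 \times \cdots \times S_n$, and $\V$ is the external direct sum of variations $\V_i$ on the $S_i$. We use the index $i$ for the objects attached to $\V_i$. Then
\[
G = \prod_i G_i, \qquad \check D = \prod_i \check D_i, \qquad \varphi = \prod_i \varphi_i.
\]
The group $P$ is contained in $\prod P_i$ and surjects onto each factor. So the projections $N_i$ of any $N \in \cN$ satisfy $N_i \in \cN_i$ and $\prod N_i \in \cN$.

Let $O \subseteq \tilde S$ be open and connected. Let $\beta$ be an algebraic holomorphic map on a neighborhood of $\varphi(O)$, and put
\[
f = \beta\circ\varphi|_O, \qquad \rho_N = \max_{s \in O}\dim_{\C}\dd\beta(\fn\varphi(s)).
\]

\begin{prop}\label{PropProduct}
There exist $N_i \in \cN_i$ such that $N^+ = \prod_i N_i$ satisfies
\[
\rank_{\C} f = d_{N^+} + \rho_{N^+}.
\]
\end{prop}

\begin{proof}
\noindent\framebox{Step 1: a subgroup which computes the rank.}
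Take a general point of $O$ at which $\rank_{\C}f$ and all the $\rho_N$ are attained. Near this point, the level set of $f$ through it is a connected manifold $L$ of dimension $\dim S - \rank_{\C} f$. Define $Y$, $s$, $z$ and $N$ as in \S\ref{SectionAS}. We avoid countably many further proper analytic subsets of $L$, so that $\rank_{\C}f$ and all the $\rho_{N'}$, for $N' \in \cN$, are still attained at $s$.

The set $\varphi(L)$ lies in $N(\C)z \cap \beta^{-1}(\beta(z))$. At $z$, this intersection has codimension at least $\rho_N$ in $N(\C)z$. By \S\ref{SubsectionAlgMaps}, we get $\dim\varphi(L)^{\Zar} \le \dim N(\C)z - \rho_N$. So Lemma~\ref{LemmaAS} gives
\begin{equation}\label{EqStep1}
d_N + \rho_N \le \rank_{\C} f.
\end{equation}

Let $N_i$ be the projections of $N$, let $N^+ = \prod N_i$, and let $T = \dd\varphi(T_s\tilde S)$. We will prove
\begin{equation}\label{EqSaturation}
\fn^+ z \subseteq \fn z + T.
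\end{equation}
This suffices. Indeed, Lemma~\ref{LemmaLinear}(i) and (iii), with $B = \dd\beta_z$, then give
\[
\rank_{\C}f \le d_{N^+}+\rho_{N^+} \le d_N+\rho_N,
\]
and equality holds by \eqref{EqStep1}.

By symmetry it is enough to treat the first factor of $\fn^+$. In the rest of the proof, groups and Lie algebras are taken over $\C$, and $\fg_1$ is viewed as the first summand of $\fg$.

\smallskip
\noindent\framebox{Step 2: an auxiliary normal subgroup.}
Let $q \colon \check D \to N\backslash\check D$ be the quotient, and put $w = q(z)$. Since $s$ is general, $q\circ\varphi$ has constant rank near $s$. So it maps a neighborhood $O'$ of $s$ submersively onto a submanifold $M$, and $T_wM = \dd q(T)$. Set
\[
\fa = \{\xi \in \fn_1 : \xi w \in T_wM\}.
\]
Since $\fn$ is an ideal of $\fg$, we have $[\fg_1,\fn_1] = [\fg_1,\fn] \subseteq \fn$. Also $\fn$ acts trivially on $N\backslash \check D$. Hence
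\[
[\fg_1,\fn_1] \subseteq \fa \subseteq \fn_1.
\]
The group $N_1/[G_1,N_1]$ is connected and central in $G_1/[G_1,N_1]$, whose radical is unipotent by (H2). So it is a vector group. It follows that $\fa$ is the Lie algebra of a connected normal algebraic subgroup $A$ of $G_1$.

\smallskip
\noindent\framebox{Step 3: the first projection of $Y$ lies in one $A$-orbit.}
Let $y \in \tilde Y$ be close to $s$, and let $v = (v_1,\ldots,v_n) \in T_y\tilde Y$. By Lemma~\ref{LemmaAS}, we have $q(\varphi(y)) = w$ and $\dd\varphi(v) = \xi\varphi(y)$ for some $\xi = (\xi_1,\ldots,\xi_n) \in \fn$.

Because $S$ is a product, $(v_1,0,\ldots,0)$ is again tangent to $O'$, and its image under $\dd\varphi$ is $\xi_1\varphi(y)$. Applying $\dd q$, we find $\xi_1 w \in T_wM$. Thus $\xi_1 \in \fa$.

This shows that the holomorphic map
\[
\tilde Y \longrightarrow \tilde S_1 \xrightarrow{\ \varphi_1\ } \check D_1 \longrightarrow A\backslash\check D_1
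\]
has zero differential near $s$. So it is constant on $\tilde Y$. In particular $\gamma_1z_1 \in Az_1$ for every $\gamma = (\gamma_i)$ in the monodromy group of $Y^{\sm}$. Those $\gamma$ which lie in $N$ are Zariski dense in $N$, and $Az_1$ is closed. Hence $N_1z_1 = Az_1$.

Therefore $\fn_1z = \fa z$. By the definition of $\fa$, we have $\dd q(\fa z) \subseteq \dd q(T)$. The kernel of $\dd q$ at $z$ is $\fn z$. So $\fn_1 z \subseteq \fn z + T$, which proves \eqref{EqSaturation}.
\end{proof}

\begin{rmk}\label{RmkAmoeba}
Steps 2 and 3 cannot be omitted. For $X \subseteq \mathbb{G}_{\mathrm m}^t$, the periods are $u = (2\pi i)^{-1}\log x$, and the amoeba map is a multiple of $\mathrm{Im}\,u$. Its complexification is $(u,u') \mapsto (u-u')/2i$, whose fibers are the orbits of the diagonal subgroup. For that subgroup \eqref{EqStep1} is a tautology.
\end{rmk}

\section{From holomorphic maps to Nash maps}\label{SectionReal}

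In this section we prove Theorem~\ref{ThmMain}. Put $f = \beta\circ\varphi|_O$. Lemma~\ref{LemmaLinear}(i), over $\R$, gives $\rank f \le 2d_N+r_N$ for every $N \in \cN$. We have to find an $N$ for which equality holds. Shrinking $O$ changes none of these numbers.

\subsection{The conjugate variation}
Let $S'$ be the complex conjugate variety of $S$. It has the same underlying real manifold. Let $\V'$ be the variation on $S'$ with the same local system and weight filtration as $\V$, and with Hodge filtration $\overline F$. It is again admissible and graded-polarizable. Its period map is $\varphi' = \overline{\varphi}$, with values in the conjugate orbit $\check D'$.

The functor $(V,W,F) \mapsto (V,W,\overline F)$ is a tensor automorphism of the category of mixed Hodge structures which fixes the underlying vector spaces. So $\V$ and $\V'$ have the same $G$, $P$ and $\cN$.

In algebraic local coordinates $u$ on $\check D$, each component of $\beta$ is a convergent power series in $(u,\overline u)$ which is algebraic over $\C(u,\overline u)$; see \cite[\S 8.1]{BCR}. After shrinking $O$, there is therefore an algebraic holomorphic map $\beta_{\C}$, defined near $\varphi(O)\times\varphi'(O)$ in $\check D\times\check D'$, with
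\[
\beta_{\C}(z,\overline z) = \beta(z).
\]
Put $f_{\C} = \beta_{\C}\circ(\varphi\times\varphi')$. It is holomorphic on $O\times O \subseteq \tilde S\times\tilde S'$.

\subsection{Proof of Theorem~\ref{ThmMain}}
Proposition~\ref{PropProduct}, applied to $S\times S'$, gives $N_1,N_2 \in \cN$ with
\begin{equation}\label{EqTwoGroups}
\rank_{\C}f_{\C} = d_{N_1\times N_2}+\rho_{N_1\times N_2}.
\end{equation}
Set $N = N_1N_2 \in \cN$.

The diagonal of $O\times O$ is totally real of maximal dimension, so it lies in no proper complex analytic subset. Hence we can choose $s \in O$ such that the three numbers in \eqref{EqTwoGroups} are attained at $(s,s)$, and such that $\rank f$, $d_N$ and $r_N$ are attained at $s$. Let $z = \varphi(s)$ and $T = \dd\varphi(T_s\tilde S)$.

The tangent space of $\check D\times\check D'$ at $(z,\overline z)$ is the complexification of the real vector space $T_z\check D$. Under this identification, $\dd\beta_{\C}$ is the complexification of $\dd\beta_z$. A complex subspace $E \subseteq T_z\check D$ has complexification $E\oplus\overline E$, and conjugation exchanges the two summands.

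Apply Lemma~\ref{LemmaLinear} to $\dd\beta_{\C}$ and $T\oplus\overline T$. Since $N_2$ is defined over $\Q$, we have $\fn_2\overline z = \overline{\fn_2z}$. So \eqref{EqTwoGroups} says that $\fn_1z\oplus\overline{\fn_2z}$ gives equality in Lemma~\ref{LemmaLinear}(i). By conjugation, so does $\fn_2z\oplus\overline{\fn_1z}$. By Lemma~\ref{LemmaLinear}(ii), so does their sum, which is $\fn z\oplus\overline{\fn z}$. Returning to real vector spaces, we obtain
\[
\dim_{\R}\dd\beta(T) = \dim_{\R}\big((T+\fn z)/\fn z\big) + \dim_{\R}\dd\beta(\fn z).
\]
This is the equality $\rank f = 2d_N+r_N$.

If $S = \prod S_i$, apply Proposition~\ref{PropProduct} to the finer decomposition $\prod S_i\times\prod S_i'$. Then $N_1$ and $N_2$ are product subgroups, and so is $N$. \qed

\section{Summary on the generic rank of the Betti map}\label{SectionSummary}

\subsection{Proof of Theorems~\ref{ThmAllWeights} and \ref{ThmHeights}}
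Apply Theorem~\ref{ThmMain} to $\beta = b$ and to $\beta = \delta$. In both cases $r_N$ is given by Lemma~\ref{LemmaOrbit}. \qed

\subsection{Normal functions of any weight}
Let $\V$ be an admissible extension of $\Z(0)$ by a pure variation of negative weight, with fiber $H \subseteq V$. A real splitting of $W$ is the same as a real lift of $1 \in \Z(0)$. Subtracting this lift from a fixed integral one, we view $b_{\V}$ as a map to $H_{\R}$. We identify $W_{-1}\gl(V)$ with $H$.

For a $P$-stable subspace $H' \subseteq H$, let $d_{H'}$ be the generic complex rank of the period map of $V/H'$. We say that $\V$ is \textit{generating} if the extension of $P$-modules
\[
0 \to H/H' \to V/H' \to \Q \to 0
\]
is non-split for every such $H' \ne H$.

\begin{prop}\label{PropNormalFunction}
Assume that $\V$ is generating. Let $O \subseteq \tilde S$ be open and connected, and let $\psi$ be a Nash map on a neighborhood of $b_{\V}(O)$ in $H_{\R}$. Then
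\[
\rank(\psi\circ b_{\V}|_O) = \min_{H'}\Big(2d_{H'} + \max_{s\in O}\dim \dd\psi_{b_{\V}(s)}(H'_{\R})\Big),
\]
where $H'$ runs over the $P$-stable subspaces of $H$.
\end{prop}

\begin{proof}
The map $b_{\V}$ modulo $H'_{\R}$ factors through the period map of $V/H'$. So at each point, $\dd b_{\V}$ maps a subspace of real codimension at most $2d_{H'}$ into $H'_{\R}$. This proves $\le$.

For $\ge$, let $N \in \cN$ and set $H' = W_{-1}\fn$. This subspace is $P$-stable. By Lemma~\ref{LemmaOrbit}, the number $r_N$ for $\beta = \psi\circ b$ equals the second term of the formula. By Theorem~\ref{ThmMain} it suffices to prove
\begin{equation}\label{EqCompare}
d_{W_{-1}\fn} \le d_N.
\end{equation}
For this we show that $N$ acts trivially on $V/H'$.

The unipotent radical of $P$ acts trivially on $V/W_{-1}\fp$, so this $P$-module is semisimple. As $\V$ is generating, we get $W_{-1}\fp = H$. For $\xi \in \fn$ and $h \in H = W_{-1}\fp$, normality gives $\xi(h) = [\xi,h] \in H'$. Thus $\fn$ acts by zero on $H/H'$, and also on $V/H$. Hence its image in $\gl(V/H')$ is abelian. This image is also a quotient of $\fn/W_{-1}\fn$, which is semisimple by (H2). So the image is zero.
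\end{proof}

\subsection{Proof of Theorem~\ref{ThmAbelian}}
Pull $\cA$ back to $X^{\sm}$. The tautological section defines an admissible extension $\V$ of $\Z(0)$ by the first homology of the fibers \cite{Andre}. Here $\delta = 0$, and the real lift of $1$ is the unique real lift in $F^0$. So $b_{\V}$ is the Betti map $b$ of the introduction, for a suitable choice of the integral lift.

A $P$-stable subspace of $H$ defines a subvariation over a finite \'etale covering of $X^{\sm}$, and hence an abelian subscheme \cite[4.4.3]{Deligne}. Abelian subvarieties do not change under an extension of algebraically closed fields. So the $P$-stable subspaces $H'$ are exactly the rational homology groups of the abelian subschemes $\cB$ of $\cA$.

The period map of $V/H'$ is a local lift of the map from $X^{\sm}$ to the universal abelian variety defined by $\cA/\cB$. Hence $d_{H'} = d_{\cB}$. If $V/H'$ splits, then the image of $X$ in $\cA/\cB$ is torsion. Since $\Z X$ is Zariski dense, this forces $\cB = \cA$. So $\V$ is generating, and Proposition~\ref{PropNormalFunction} applies. \qed

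\subsection{Proof of Corollary~\ref{CorSimple}}
The only abelian subschemes are $0$ and $\cA$. So Theorem~\ref{ThmAbelian} reads
\begin{equation}\label{EqSimple}
\rank(\psi\circ b) = \min\Big(2d,\ \max_{x\in O}\rank \dd\psi_{b(x)}\Big).
\end{equation}

(i) We claim that $b(O)$ is Zariski dense in $\R^{2g}$. Otherwise let $\psi$ be a non-zero polynomial of least degree vanishing on it. Then $\dd\psi$ does not vanish identically on $b(O)$, and \eqref{EqSimple} gives $0 = \min(2d,1)$, which is absurd. Now if $\psi$ has $m$ algebraically independent components, then $\dd\psi$ has rank $m$ at some point of $b(O)$. We conclude by \eqref{EqSimple}.

(ii) The upper bound is clear. By the last assertion of Theorem~\ref{ThmMain}, the rank equals $2\sum_i d_{N_i}+r_N$ for some $N = \prod N_i$. If some $W_{-1}\fn_i$ is non-zero, then it equals $H$, and $r_N = 2g$ by Lemma~\ref{LemmaOrbit}. Otherwise $d_{N_i} \ge d$ for all $i$, by \eqref{EqCompare}. \qed

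\section{Zariski closedness of the degeneracy locus}\label{SectionClosed}

In this section we prove Theorem~\ref{ThmClosed}. We first express the term $\dim W_{-1}\fn$ of Theorem~\ref{ThmAllWeights} through the tangent space $\fn z$, without using the real structure. Let $\GL^W$ be the group of automorphisms of $(V_{\C},W)$.

\subsection{A function on subspaces}
For $z = F \in \Fl$, we have $T_z\Fl = \gl/F^0\gl$, where $\gl = \gl(V_{\C})$. Let $\Phi_z$ be the image of $W_{-1}\gl$ in $T_z\Fl$. Let $\Lambda_z \subseteq \Phi_z$ be the image of $\sum_{p<0}F^p\gl\cap W_{p-1}\gl$. For a complex subspace $E \subseteq T_z\Fl$, set
\[
\nu(E) = \dim (E\cap\Phi_z) + \dim \big((E\cap\Phi_z+\Lambda_z)/\Lambda_z\big).
\]
This is a constructible function of $(z,E)$, invariant under $\GL^W$.

\begin{lemma}\label{LemmaNu}
\begin{enumerate}
\item[(i)] If $E\cap E'$ has codimension $c$ in $E$, then $\nu(E) \le \nu(E')+2c$.
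\item[(ii)] If $z$ defines a mixed Hodge structure and $\fn$ is a mixed Hodge substructure of $\gl(V)$, then $\nu(\fn z) = \dim W_{-1}\fn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each term of $\nu$ is monotone in $E$, and drops by at most $c$ on a subspace of codimension $c$. This proves (i).

For (ii), identify $T_z\Fl$ with $\bigoplus_{p<0}I^{p,q}(\gl)$. Then $\Phi_z$ is the part with $p+q<0$, and $\Lambda_z$ is the part with $q<0$. Let $h^{p,q}$ be the Hodge numbers of $W_{-1}\fn$. Then
\[
\nu(\fn z) = \sum_{p<0}h^{p,q}+\sum_{q\ge0}h^{p,q}.
\]
By Hodge symmetry the second sum is $\sum_{p\ge0}h^{p,q}$.
\end{proof}

\subsection{A constructible condition}
Fix a $\GL(V)$-equivariant projective embedding of $\Fl$. Let $N \subseteq \GL(V_{\C})$ be a connected algebraic subgroup whose radical is unipotent. Then $\fn$ has a basis $\xi_1,\ldots,\xi_r$ of nilpotent matrices. For $z \in \Fl$, the map
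\[
(t_1,\ldots,t_r) \mapsto e^{t_1\xi_1}\cdots e^{t_r\xi_r}z
\]
is dominant onto the orbit $Nz$, and is given by polynomials of bounded degree. So the closure of $Nz$ has degree at most some $\ell$ which is independent of $N$ and $z$. A variety of degree at most $\ell$ is cut out by forms of degree $\ell$, scheme-theoretically at its smooth points (use cones over its general linear projections).

Let $R$ be the dimension of the space of forms of degree $\ell$. For integers $k,u \ge 0$, let $S_{k,u} \subseteq S$ be the set of points $s$ with the following property. For a local period map $\varphi$ at $s$, with $z = \varphi(s)$, there is an $R$-tuple $\Pi$ of forms of degree $\ell$ such that
\begin{equation}\label{EqCondition}
\Pi(z) = 0, \qquad \nu(\ker \dd\Pi_z) \le u, \qquad \dim_s\{\Pi\circ\varphi = 0\} \ge k.
\end{equation}
The property does not change if $\varphi$ is replaced by $h\circ\varphi$ with $h \in \GL^W$.

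\begin{lemma}\label{LemmaConstructible}
The set $S_{k,u}$ is constructible.
\end{lemma}

\begin{proof}
By admissibility, the vector bundle $\mathcal V = \V\otimes\mathcal O_S$, its connection, and the filtrations $W$ and $F$ are algebraic. Let $\mathcal P$ be the variety of pairs $(s,e)$, where $e \colon \mathcal V_s \to V_{\C}$ is an isomorphism preserving $W$. Extending $e$ by parallel transport gives a germ $\varphi_{s,e} \colon (S,s) \to \Fl$. These germs are exactly the translates $h\circ\varphi$ with $h \in \GL^W$. In algebraic local coordinates, their Taylor coefficients are regular functions of $(s,e)$.

Consider \eqref{EqCondition} for $\varphi_{s,e}$, as a condition on $(s,e,\Pi)$. Its first two parts are constructible. For the third, let $(\mathcal O,\mathfrak m)$ be the local ring of $\{\Pi\circ\varphi_{s,e} = 0\}$ at $s$. By Noether normalization of its graded ring, $\mathcal O$ has dimension at least $k$ if and only if
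\[
\dim_{\C}\mathcal O/\mathfrak m^{j+1} \ge \binom{j+k}{k} \qquad \text{for all } j \ge 0.
\]
Each of these inequalities is an upper bound for the rank of a matrix of Taylor coefficients. So together they define a Zariski closed condition. We conclude by Chevalley's theorem.
\end{proof}

\subsection{An auxiliary proposition}

\begin{prop}\label{PropDense}
If the union of the subvarieties $Y$ with $\kappa(Y) \ge t$ is Zariski dense in $S$, then $\kappa(S) \ge t$.
\end{prop}

\begin{proof}
Let $\kappa(Y) \ge t$. Theorem~\ref{ThmAllWeights}, applied to $Y^{\sm}$, gives a subgroup $N$ for which the integers $k = \dim Y-d_N$ and $u = \dim W_{-1}\fn$ satisfy
\begin{equation}\label{Eqku}
2k-u \ge t.
\end{equation}
The radical of $N$ is unipotent by (H2). At any point $y \in Y^{\sm}$, take for $\Pi$ equations of the closure of $N(\C)\varphi(y)$. Every fiber of the quotient period map of $Y^{\sm}$ has dimension at least $k$ at each of its points. Together with Lemma~\ref{LemmaNu}(ii), this shows that $Y^{\sm} \subseteq S_{k,u}$.

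Only finitely many pairs $(k,u)$ occur. So $S_{k,u}$ is Zariski dense for some pair satisfying \eqref{Eqku}. By Lemma~\ref{LemmaConstructible}, it contains the image of a general point $s \in \tilde S$. Put $z = \varphi(s)$, choose $\Pi$ as in \eqref{EqCondition}, and set $E' = \ker\dd\Pi_z$. Let $L$ be a local irreducible component of $\{\Pi\circ\varphi = 0\}$ through $s$, of dimension at least $k$.

Now let $N \in \cN$ be the group attached to $L$ by Lemma~\ref{LemmaAS}, and let $c$ be the codimension of $\fn z\cap E'$ in $\fn z$. The Zariski closure of $\varphi(L)$ in $\check D$ is irreducible, passes through $z$, and lies in $N(\C)z\cap\{\Pi = 0\}$. So its dimension is at most $\dim(\fn z\cap E')$. Lemma~\ref{LemmaAS} gives
\[
d_N+c \le \dim S-k.
\]
Lemma~\ref{LemmaNu} gives $\dim W_{-1}\fn \le u+2c$. By Theorem~\ref{ThmAllWeights} and \eqref{Eqku},
\[
\rank b_{\V} \le 2d_N+u+2c \le 2\dim S-2k+u \le 2\dim S-t. \qedhere
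\]
\end{proof}

\subsection{Proof of Theorem~\ref{ThmClosed}}
Let $\Sigma$ be the union of the $Y$ with $\kappa(Y) \ge t$, and let $Z$ be an irreducible component of its Zariski closure. The points of $\Sigma\cap Z^{\sm}$ which lie on no other component are Zariski dense in $Z$. Any $Y$ with $\kappa(Y) \ge t$ through such a point is contained in $Z$. So Proposition~\ref{PropDense} applies to $Z^{\sm}$ and gives $\kappa(Z) \ge t$. In particular $Z \subseteq \Sigma$. \qed

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \textit{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem{ACZ} Y.~Andr\'e, P.~Corvaja and U.~Zannier, \textit{The Betti map associated to a section of an abelian scheme} (with an appendix by Z.~Gao), Invent. Math. \textbf{222} (2020), 161--202.

\bibitem{BU} G.~Baldi and D.~Urbanik, \textit{Effective atypical intersections and applications to orbit closures}, preprint, 2024.

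\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \textit{Real algebraic geometry}, Springer, 1998.

\bibitem{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, \textit{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986), 457--535.

\bibitem{Chiu} K.~C.~T.~Chiu, \textit{Ax--Schanuel for variations of mixed Hodge structures}, Math. Ann. (2025).

\bibitem{Debarre} O.~Debarre, \textit{Complex tori and abelian varieties}, SMF/AMS Texts and Monographs \textbf{11}, 2005.

\bibitem{Deligne} P.~Deligne, \textit{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{DRY} J.~Draisma, J.~Rau and C.~H.~Yuen, \textit{The dimension of an amoeba}, Bull. Lond. Math. Soc. \textbf{52} (2020), 16--23.

\bibitem{Gao} Z.~Gao, \textit{Generic rank of Betti map and unlikely intersections}, Compos. Math. \textbf{156} (2020), 2469--2509; corrigendum, \textbf{157} (2021).

\bibitem{GK} Z.~Gao and B.~Klingler, \textit{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. (2024).

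\bibitem{GZ} Z.~Gao and S.-W.~Zhang, \textit{Rank of normal functions and Betti strata}, arXiv:2601.11805.

\bibitem{Hain} R.~Hain, \textit{Biextensions and heights associated to curves of odd genus}, Duke Math. J. \textbf{61} (1990), 859--898.

\bibitem{HLY} Z.~Han, W.~Luo and J.~Yu, \textit{Uniform Mordell--Lang conjecture for semiabelian varieties}, arXiv:2609.17233.

\bibitem{ND} K.-H.~Nguyen-Dang, \textit{Torsion, Betti rank, and small points in semiabelian schemes}, arXiv:2609.14927.

\end{thebibliography}

\end{document}
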